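\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks[4]

\begin{document}
\title[Decay threshold and symmetry]{A Sharp Decay Threshold for the Radial Symmetry of Ground States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a positive entire solution of $-\Delta u=f(u)$ that
vanishes at infinity must be radially symmetric. For nonlinearities of one
sign near zero, the answer is positive in dimensions two and three and
negative in every dimension $n\ge4$. More precisely, we prove symmetry
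whenever $u=o(|x|^{-(n-3)/2})$, by means of a Pohozaev identity with a
nonnegative defect measure. For $n\ge4$ and each smaller decay exponent, we
construct an increasing convex nonlinearity, comparable to a power, with a
nonradial solution having infinitely many peaks. The nonlinearity is
recovered from a prescribed near-critical profile and continued periodically
in $\log u$. We also show that all positive entire solutions of the
supercritical Lane--Emden equation in $\R^3$ are radial, with no assumption
at infinity.
\end{abstract}

\maketitle

\section{Introduction and main results}

A ground state of
\begin{equation}\label{eq:main}
-\Delta u=f(u)\quad\hbox{in }\R^n,\qquad n\ge2,
\end{equation}
is a positive $C^2$ solution that tends to zero at infinity. No
integrability is required. Gidas, Ni and Nirenberg~\cite{GNN} proved by
moving planes that ground states are radial when $f'(0)<0$, or when they
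decay sufficiently fast; see also~\cite{Li}. Li and Ni~\cite{LN} showed that
it is enough to have $f'\le0$ near zero. Brock's continuous
rearrangement~\cite{Brock} replaces such monotonicity by integrability
assumptions, which include finite Dirichlet energy. These results leave out
the slowly decaying solutions that occur when $f$ increases near zero.

The model for this case is $f(u)=u^p$ with $p>(n+2)/(n-2)$.
Zou~\cite{Zou} proved radial symmetry for it when $(n-3)p<n+1$ and
$u=O(|x|^{-2/(p-1)})$. Guo~\cite{Guo} treated larger exponents under more
precise asymptotic assumptions. On the other side, the nonradial solutions
of Dancer~\cite{Dancer} and Malchiodi~\cite{Malchiodi} do not vanish at
infinity, and those of Dancer, Guo and Wei~\cite{DGW} are singular at the
origin. To our knowledge, the question whether every ground state is radial
has remained open in each dimension $n\ge3$, even for increasing convex
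$f\in C^1$. We refer to~\cite{Ni} for a survey of the symmetry problem.

Our standing assumption is that $f$ is continuous on $[0,\infty)$ and
locally Lipschitz on $(0,\infty)$. We write $F(t)=\int_0^tf$ and, for
$n\ge3$,
\[
N=n-2,\qquad p_S=\frac{n+2}{n-2}.
\]
The relevant decay rate comes from the Pohozaev identity for translations.
With $u_1=\partial u/\partial x_1$, put
\begin{equation}\label{eq:flux}
J[u]=u_1\nabla u-\Bigl(\frac12|\nabla u|^2-F(u)\Bigr)e_1.
\end{equation}
Then $\dv J[u]=u_1(\Delta u+f(u))$. If $u$ behaves like $|x|^{-\alpha}$,
the gradient terms contribute a flux of order $R^{n-3-2\alpha}$ through a
hemisphere of radius $R$. This singles out the exponent
\[
\alpha_*=\frac{n-3}2.
\]

\begin{theorem}\label{thm:symmetry}
Let $n\ge2$, and suppose that $f\ge0$ or $f\le0$ on some interval
$(0,t_0)$. Every ground state of \eqref{eq:main} with
$u(x)=o(|x|^{-\alpha_*})$ as $|x|\to\infty$ is radially symmetric about a
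point. In particular, every ground state is radially symmetric if $n=2$ or
$n=3$.
\end{theorem}

The inequality $2/(p-1)>\alpha_*$ is equivalent to $(n-3)p<n+1$, so
Theorem~\ref{thm:symmetry} contains Zou's symmetry theorem. It requires no
homogeneity of $f$. The next result shows that the exponent cannot be
lowered, and it answers the symmetry question negatively in all remaining
dimensions.

\begin{theorem}\label{thm:nonradial}
Let $n\ge4$, $p>(n+1)/(n-3)$ and $\varepsilon>0$. There is an increasing
convex function $f\in C^1([0,\infty))\cap C^\infty((0,\infty))$ such that
$t^{-p}f(t)$ is positive and periodic in $\log t$,
\begin{equation}\label{eq:exponentbounds}
p_S-\varepsilon\le\frac{tf'(t)}{f(t)}\le p+\varepsilon\qquad(t>0),
\end{equation}
and \eqref{eq:main} has a ground state $u$ which is not radial about any
point. This solution has infinitely many local maxima and satisfies
\[
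u(x)=O(|x|^{-\alpha_p}),\qquad \alpha_p=\frac{n-1}{(n-2)p-n}.
\]
Here $\alpha_p\uparrow\alpha_*$ as $p\downarrow(n+1)/(n-3)$.
\end{theorem}

Our approach is modeled on the work of Deng and Zhang~\cite{DZ} on radial
solutions of $-\Delta U=c(|x|)U^p$ with subcritical $p$ and double-bounded
$c$. They express the Pohozaev obstruction through a nonnegative defect
measure. They prove its sharpness by prescribing the slope of a
near-critical solution and reading the coefficient off the equation, and they
repeat the resulting profile at separated scales. We carry both steps over
to the symmetry problem, which is not considered in~\cite{DZ}.

For Theorem~\ref{thm:symmetry}, the defect measure is $\dv J[v]$, where $v$
is the largest minorant of $u$ that is symmetric and decreasing with respect
to a given hyperplane. The conservation law for $J[u]$ is the one behind the
Hamiltonian identities of~\cite{Gui}. Vanishing of the defect gives a form
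of Brock's local symmetry~\cite{Brock}. The argument is also related to the
Steiner symmetrization with constant speed used in~\cite{CHVY} for steady
states of finite mass.

For Theorem~\ref{thm:nonradial}, we prescribe a decreasing radial profile
and recover $f$ from it. Periodicity in $\log t$ then gives fast-decay
solutions at a geometric sequence of scales. The Pohozaev identity excludes
such solutions if $tf'/f\ge p_S$, so the lower bound in
\eqref{eq:exponentbounds} is optimal for this construction. We place the
profiles along a line, with heights tending to zero and masses tending to
infinity, so that their Newtonian attractions balance. Gluing of infinitely
many peaks has precedents in~\cite{Malchiodi,LWX}, where the peaks have
comparable heights.

In dimension three, the proof of Theorem~\ref{thm:symmetry} needs only an
energy bound which holds automatically for pure powers.

\begin{theorem}\label{thm:three}
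Let $p>5$. Every positive $C^2$ solution of $-\Delta u=u^p$ in $\R^3$ is
radially symmetric about a point.
\end{theorem}

Neither decay nor boundedness is assumed. Together with the theorems of Gidas
and Spruck~\cite{GS} for $1<p<5$ and of Caffarelli, Gidas and
Spruck~\cite{CGS} for $p=5$, this classifies the positive entire solutions
in $\R^3$ for all $p>1$. The energy bound is obtained by the method of
Serrin and Zou~\cite{SZ} and Souplet~\cite{Souplet}.

Three cases are not decided here: the endpoint decay $O(|x|^{-\alpha_*})$
for $n\ge4$, slowly decaying ground states of the pure power equation for
$n\ge4$, and nonlinearities that change sign infinitely often near zero for
$n=2,3$. Section~\ref{sec:symmetry} proves Theorems~\ref{thm:symmetry}
and~\ref{thm:three}. Section~\ref{sec:profile} constructs the nonlinearity,
and Section~\ref{sec:masses} finds the positions of the peaks.
Section~\ref{sec:gluing} completes the proof of
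Theorem~\ref{thm:nonradial}.

\section{Symmetry above the decay threshold}\label{sec:symmetry}

We begin with a defect estimate for one hyperplane. It gives symmetry when
the energy grows sublinearly. The last two subsections verify this growth
condition in the settings of Theorems~\ref{thm:symmetry}
and~\ref{thm:three}. Write $x=(x_1,x')$, $\R^n_+=\{x_1>0\}$ and
\[
F_\flat(t)=\max_{[0,t]}F-F(t)\ge0.
\]

\subsection{The defect balance}

For a positive solution $u\in C^2(\R^n)$ of \eqref{eq:main}, set
\begin{equation}\label{eq:minorant}
u^*(x)=u(-x_1,x'),\qquad v(x)=\min_{|s|\le1}u(sx_1,x').
\end{equation}
The function $v$ is positive and locally Lipschitz, $v\le u$, and $v$ is
nonincreasing in $x_1$ on $\R^n_+$.

\begin{lemma}\label{lem:defect}
The distribution $\nu=\dv J[v]$ is a nonnegative measure on $\R^n_+$, and
\begin{equation}\label{eq:defectbound}
\nu(\R^n_+\cap B_R)\le\frac{C_n}R\int_{B_{2R}\setminus B_R}
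\bigl(|\nabla u|^2+F_\flat(u)\bigr)\,dx\qquad(R>0).
\end{equation}
\end{lemma}
\begin{proof}
Fix $x^0\in\R^n_+$ and let $s$ attain the minimum in \eqref{eq:minorant} at
$x^0$. Define
\[
\widetilde u(x)=
\begin{cases}
u(sx_1,x'),&|s|=1,\\
u(x_1-(1-s)x^0_1,x'),&|s|<1.
\end{cases}
\]
In both cases $\widetilde u$ solves \eqref{eq:main}, $v\le\widetilde u$
near $x^0$, and equality holds at $x^0$. A $C^2$ function touching $v$ from
below at $x^0$ also touches $\widetilde u$ from below. Hence
$-\Delta v\ge f(v)$ in the viscosity sense. On a ball, subtract a $C^2$
solution of the Poisson equation with Lipschitz right side $f(v)$. The
difference is superharmonic, so the inequality also holds in distributions.

Let a superscript $\epsilon$ denote mollification. On compact subsets of
$\R^n_+$ and for small $\epsilon$, both $v^\epsilon_1$ and
$\Delta v^\epsilon+f(v)^\epsilon$ are nonpositive. Their product is
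\[
\dv\Bigl(v_1^\epsilon\nabla v^\epsilon-\frac12|\nabla v^\epsilon|^2e_1\Bigr)
+v_1^\epsilon f(v)^\epsilon\ge0.
\]
Since $\nabla v^\epsilon\to\nabla v$ in $L^2_{\mathrm{loc}}$, we obtain
$\nu\ge0$.

If $v$ is differentiable at $x^0$, then
$\nabla v(x^0)=\nabla\widetilde u(x^0)$. When $|s|<1$, the minimum is
interior and $v_1(x^0)=0$. Also, the first component
$J_1[v]=\frac12v_1^2-\frac12|\nabla_{x'}v|^2+F(v)$ is even in $v_1$.
Consequently, almost everywhere in $\R^n_+$,
\begin{equation}\label{eq:minorantgradient}
|v_1||\nabla v|\le|\nabla u|^2+|\nabla u^*|^2,\qquad
J_1[v](x)=J_1[u](sx_1,x'),
\end{equation}
where $s=s(x)\in[-1,1]$. In particular, $J_1[v]-J_1[u]\to0$ as
$x_1\downarrow0$, essentially uniformly for bounded $x'$.

Let $\chi\in C_c^\infty(B_{2R})$ be radially nonincreasing, equal to one on
$B_R$, with $|\nabla\chi|\le2/R$. Let $\vartheta$ be smooth and
nondecreasing, equal to zero on $(-\infty,\frac12]$ and one on
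$[1,\infty)$. Test $\nu=\dv(J[v]-J[u])$ with $\chi\vartheta(x_1/\epsilon)$.
The term containing $\vartheta'$ tends to zero with $\epsilon$, by the last
observation. Thus
\[
\int_{\R^n_+}\chi\,d\nu=\int_{\R^n_+}\nabla\chi\cdot(J[u]-J[v])\,dx.
\]
The integrand on the right equals
\[
\nabla\chi\cdot(u_1\nabla u-v_1\nabla v)
+\chi_1\Bigl(\frac12|\nabla v|^2-\frac12|\nabla u|^2+F(u)-F(v)\Bigr).
\]
Since $\chi_1\le0$ in $\R^n_+$, the term $\chi_1|\nabla v|^2/2$ can be
dropped. Moreover, $F(v)-F(u)\le F_\flat(u)$. Together with
\eqref{eq:minorantgradient}, this proves \eqref{eq:defectbound}.
\end{proof}

\subsection{Rigidity under sublinear energy growth}

A transversal crossing of $u$ and $u^*$ at the end of a chord carries
positive defect. If the defect vanishes for all hyperplanes, neighboring
chords must therefore have their midpoints on a common hyperplane.

\begin{proposition}\label{prop:rigidity}
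Let $u\in C^2(\R^n)$ be a positive solution of \eqref{eq:main} with
\begin{equation}\label{eq:sublinear}
\liminf_{R\to\infty}\frac1R\int_{B_{4R}\setminus B_R}
\bigl(|\nabla u|^2+F_\flat(u)\bigr)\,dx=0.
\end{equation}
Suppose that for every unit vector $e$ there is $x\in\R^n$ such that
\begin{equation}\label{eq:line}
\liminf_{t\to+\infty}u(x+te)=\liminf_{t\to-\infty}u(x+te)=0.
\end{equation}
Then $u$ is radially symmetric about a point.
\end{proposition}
\begin{proof}
For fixed $x^0$ and large $R$, the annulus
$B_{3R}(x^0)\setminus B_{3R/2}(x^0)$ lies in $B_{4R}\setminus B_R$. By
Lemma~\ref{lem:defect}, the measure $\nu$ therefore vanishes for every
choice of the origin and of the direction $e_1$.

\smallskip\noindent\emph{Regular chords.}
Call $[a,b]\times\{x'\}$ a regular chord at level $h$ if
\[
\begin{gathered}
u(a,x')=u(b,x')=h,\qquad u(t,x')>h\quad(a<t<b),\\
u_1(a,x')>0>u_1(b,x').
\end{gathered}
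\]
Such a chord exists. Indeed, restrict $u$ to a line as in \eqref{eq:line},
use Sard's theorem to choose a regular value $h\in(0,u(x))$ of the
restriction, and take the component of $\{u>h\}$ on this line that contains
$x$. We claim that every regular chord satisfies
\begin{equation}\label{eq:localsymmetry}
u_1(b,x')=-u_1(a,x'),\qquad \nabla_{x'}u(b,x')=\nabla_{x'}u(a,x').
\end{equation}

Translate so that $a=-b$. Near the two endpoints, $u$ is strictly monotone
in $x_1$. On the rest of the chord it exceeds $h$ by a fixed amount. Hence
$v=\min\{u,u^*\}$ near $(b,x')$, and $u_1,u_1^*<0$ there. Put $w=u-u^*$.
If \eqref{eq:localsymmetry} fails, then $\{w=0\}$ is a $C^2$ hypersurface
near $(b,x')$, with unit normal $\mathbf n=\nabla w/|\nabla w|$. The field
$J[v]$ is divergence free on each side of it. Its normal component has the
jump
\[
(J[u^*]-J[u])\cdot\mathbf n=-\frac12(u_1+u_1^*)|\nabla w|>0.
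\]
Here we used $u=u^*$ and $\nabla u-\nabla u^*=|\nabla w|\mathbf n$ on the
hypersurface. This contradicts $\nu=0$ and proves the claim.

\smallskip\noindent\emph{A hyperplane of symmetry.}
By the implicit function theorem, a regular chord belongs to a $C^1$ family
of regular chords with endpoints $a(h,x')$ and $b(h,x')$. For either
endpoint, the derivatives with respect to $h$ and $x'$ are $1/u_1$ and
$-\nabla_{x'}u/u_1$. Thus \eqref{eq:localsymmetry} shows that $a+b$ is
locally constant. After a translation, $u=u^*$ on an open set. The
difference solves $\Delta w+q(x)w=0$ with $q\in L^\infty_{\mathrm{loc}}$,
because $f$ is locally Lipschitz on $(0,\infty)$. Unique continuation gives
$u\equiv u^*$.

\smallskip\noindent\emph{Radial symmetry.}
Every direction is now normal to a hyperplane of symmetry. This hyperplane is
unique, since two parallel ones would make $u$ periodic in that direction,
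contrary to \eqref{eq:line}. Place the origin at the intersection of the
hyperplanes normal to $e_1,\ldots,e_n$. Then $u(-x)=u(x)$, so $x\mapsto-x$
maps each hyperplane of symmetry to a parallel one. By uniqueness, all of
them contain the origin. Hence $u$ is radial.
\end{proof}

\subsection{Ground states}

\begin{proof}[Proof of Theorem~\ref{thm:symmetry}]
Only \eqref{eq:sublinear} needs to be checked. Put
$s(R)=\sup_{|x|\ge R/4}u$, so that $R^{n-2}s(R)^2=o(R)$. For large $R$,
either $u$ or $s(R)-u$ is nonnegative and subharmonic in $\{|x|>R/4\}$.
Caccioppoli's inequality gives
\begin{equation}\label{eq:caccioppoli}
\int_{B_{4\rho}\setminus B_\rho}|\nabla u|^2\,dx\le C\rho^{n-2}s(R)^2
\qquad(\rho\ge R/2).
\end{equation}
If $f\ge0$ near zero, then $F_\flat(u)=0$ outside a ball, and
\eqref{eq:sublinear} follows.

If $f\le0$ near zero, then $F_\flat(u)=-F(u)$ outside a ball. For a vector
field $X\in C_c^1$, multiplication of \eqref{eq:main} by $X\cdot\nabla u$
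gives
\[
\Bigl|\int F(u)\dv X\,dx\Bigr|\le C\int|DX||\nabla u|^2\,dx.
\]
Choose a smooth nondecreasing $\vartheta$, equal to zero on $[0,\frac12]$
and one on $[5,\infty)$, with $\vartheta'>0$ on $[1,4]$. Take
\[
X=\bigl(\vartheta(|x|/R)-\vartheta(|x|/S)\bigr)\frac{R^nx}{|x|^n}.
\]
The part of $\dv X$ supported in $\{S/2\le|x|\le5S\}$ has $L^1$ norm
independent of $S$, and $F(u)\to0$ at infinity. Letting $S\to\infty$ and
summing \eqref{eq:caccioppoli} over annuli, we obtain
\[
\int_{B_{4R}\setminus B_R}F_\flat(u)\,dx
\le C\int_{|x|>R/2}\frac{R^n}{|x|^n}|\nabla u|^2\,dx\le CR^{n-2}s(R)^2.
\]
Thus \eqref{eq:sublinear} holds in this case as well.
\end{proof}

\subsection{The Lane--Emden equation in dimension three}

\begin{lemma}\label{lem:threeenergy}
Let $p>5$ and $\mu=2/(p-1)$. Every positive $C^2$ solution of
$-\Delta u=u^p$ in $\R^3$ satisfies, with $C=C(p)$,
\[
\int_{B_R}u^p\,dx\le CR^{1-\mu},\qquad
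\int_{B_R}|\nabla u|^2\,dx\le CR^{1-2\mu}\qquad(R>0).
\]
\end{lemma}
\begin{proof}
Replacing $u$ by $R^\mu u(Rx)$, we may take $R=1$. Test the equation with
$\chi^{2p/(p-1)}$, where $\chi$ is a cutoff equal to one on $B_2$.
H\"older's inequality gives $\int_{B_2}u^p\le C$.

Put $E(r)=1+\int_{B_r}u^{p+1}$, and define $q>1$ by
$p(p+1)(q-1)=\frac12$. Let $\frac32\le r<s\le2$. Interpolation between
$L^p$ and $L^{p+1}$ gives $\int_{B_s}u^{pq}\le CE(s)^{p(q-1)}$. By the
interior $W^{2,q}$ estimate,
\[
\|u\|_{W^{2,q}(B_{(r+s)/2})}\le C(s-r)^{-2}E(s)^{p(q-1)}.
\]
Choose $\rho\in(r,(r+s)/2)$ at which the integral of
$u^q+|\nabla u|^q+|D^2u|^q$ over $\partial B_\rho$ does not exceed its mean
over this interval. On the two-dimensional sphere, $W^{2,q}\subset L^\infty$
and $W^{1,q}\subset L^2$. Hence
\[
\|u\|_{L^\infty(\partial B_\rho)}+\|\nabla u\|_{L^2(\partial B_\rho)}
\le C(s-r)^{-3}E(s)^{p(q-1)}.
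\]
The Pohozaev identity reads
\[
\Bigl(\frac3{p+1}-\frac12\Bigr)\int_{B_\rho}u^{p+1}
=\int_{\partial B_\rho}\Bigl[\rho\Bigl(u_r^2-\frac{|\nabla u|^2}2
+\frac{u^{p+1}}{p+1}\Bigr)+\frac{uu_r}2\Bigr].
\]
Its coefficient on the left is nonzero. Therefore
\[
E(r)\le C(s-r)^{-3(p+1)}E(s)^{1/2}\le\frac12E(s)+C(s-r)^{-6(p+1)}.
\]
Iterate this inequality along $r_i=2-\lambda^i/2$, where $\lambda<1$ and
$2\lambda^{6(p+1)}>1$. Since $E(2)<\infty$, we get $E(\frac32)\le C$.
Testing the equation with $u$ times a cutoff now bounds
$\int_{B_1}|\nabla u|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Here $F_\flat=0$, so Lemma~\ref{lem:threeenergy} gives
\eqref{eq:sublinear}. It also gives $\int_{\R^3}u^p(1+|x|)^{-1}\,dx<\infty$.
By Fubini's theorem, $u^p(1+|x|)^{-1}$ is integrable on almost every line in
a given direction. Each such line satisfies \eqref{eq:line}, and
Proposition~\ref{prop:rigidity} applies.
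\end{proof}

\section{Near-critical profiles and periodic nonlinearities}\label{sec:profile}

From now on $n\ge4$ and $p>(n+1)/(n-3)$. We write
$\jy=(1+|y|^2)^{1/2}$, and $\Phi$ denotes the fundamental solution of
$-\Delta$. We use the standard bounds
\begin{equation}\label{eq:newton}
\Phi*\jy^{-b}\le C\jy^{2-b}\quad(2<b<n),\qquad
\Phi*\jy^{-b}\le C\jy^{-N}\quad(b>n).
\end{equation}
The building block for Theorem~\ref{thm:nonradial} is the following pair.

\begin{proposition}\label{prop:profile}
For every $\varepsilon>0$ there are $\omega>1$ and a positive, increasing,
convex function $f\in C^\infty((0,\infty))$ satisfying
\eqref{eq:exponentbounds} and $f(\omega t)=\omega^pf(t)$, with the following
property. Equation \eqref{eq:main} has a radially decreasing ground state
$U$ such that, for some $M>0$,
\begin{equation}\label{eq:tail}
U=Mr^{-N}(1+O(r^{-2})),\qquad -U'\asymp r^{1-n},\qquad U''=O(r^{-n})
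\end{equation}
as $r\to\infty$. Every solution of $\Delta\phi+f'(U)\phi=0$ in $\R^n$ that
tends to zero at infinity is a linear combination of
$\partial_1U,\ldots,\partial_nU$.
\end{proposition}

\subsection{Recovering the nonlinearity from the slope}

The critical profile $U_0=(1+r^2)^{-N/2}$ solves
$-\Delta U_0=nNU_0^{p_S}$. It is degenerate because of dilations. Following
the inverse construction of~\cite{DZ}, we perturb its slope
$w_0=-U_0'$ and let the equation determine the nonlinearity.

Fix a nonzero $\psi\in C_c^\infty((0,\infty))$, nondecreasing on $(0,1)$
and nonincreasing on $(1,\infty)$. For small $\tau$, define
\[
w_\tau=w_0e^{\tau\psi},\qquad U_\tau(r)=\int_r^\infty w_\tau(s)\,ds,\qquad
f_\tau(U_\tau(r))=w_\tau'+\frac{n-1}rw_\tau.
\]
Then $-\Delta U_\tau=f_\tau(U_\tau)$. We have $U_\tau=U_0$ for large $r$ and
$U_\tau=U_0+b_\tau$ for small $r$, with a constant $b_\tau=O(\tau)$. Thus
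$f_\tau(t)=nNt^{p_S}$ near zero and $f_\tau(t)=nN(t-b_\tau)^{p_S}$ near
$U_\tau(0)$. Extend $f_\tau$ to larger $t$ by the latter formula. It is
smooth and positive on $(0,\infty)$, and
\begin{equation}\label{eq:localexponent}
\beta_\tau(\sigma):=\frac{e^\sigma f_\tau'(e^\sigma)}{f_\tau(e^\sigma)}
\longrightarrow p_S\quad\hbox{in }C^1(\R)\hbox{ as }\tau\to0.
\end{equation}

\begin{lemma}\label{lem:radialnondegeneracy}
For small $\tau\ne0$, the equation $\Delta\phi+f_\tau'(U_\tau)\phi=0$ has no
nonzero radial solution in $\R^n$ that tends to zero at infinity.
\end{lemma}
\begin{proof}
Differentiating the definition of $f_\tau$ gives
\[
q_\tau:=f_\tau'(U_\tau)=\frac{n-1}{r^2}-\frac{(r^{n-1}w_\tau')'}{r^{n-1}w_\tau},
\qquad
\partial_\tau q_\tau\big|_{\tau=0}=-\frac{(r^{n-1}w_0^2\psi')'}{r^{n-1}w_0^2}.
\]
In particular, $q_\tau=q_0$ off the support of $\psi$. For $\tau=0$, the
regular radial solution is
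\[
\phi_0=\frac N2U_0+rU_0'=\varrho w_0,\qquad \varrho=\frac{1-r^2}{2r}.
\]
Let $\phi_\tau$ be the regular radial solution for $q_\tau$ which equals
$\phi_0$ near zero. For large $r$, the Wronskian
$r^{n-1}(\phi_\tau\phi_0'-\phi_0\phi_\tau')$ has the constant value
\[
D(\tau)=\int_0^\infty r^{n-1}(q_\tau-q_0)\phi_\tau\phi_0\,dr.
\]
Since $(\varrho^2)'$ has the sign of $r-1$, integration by parts yields
\[
D'(0)=\int_0^\infty r^{n-1}w_0^2\,(\varrho^2)'\,\psi'\,dr<0.
\]
For small $\tau\ne0$, the solutions $\phi_\tau$ and $\phi_0$ are therefore
independent near infinity. There $\phi_0\to0$, while the second solution
$\phi_0\int^r s^{1-n}\phi_0(s)^{-2}\,ds$ has a nonzero limit. Hence
$\phi_\tau$ does not tend to zero.
\end{proof}

\subsection{Periodic continuation}

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
Decrease $\varepsilon$ so that $p_0=p_S-\varepsilon$ satisfies $Np_0>n$ and
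$p_0(p_0-1)>\varepsilon$. Using \eqref{eq:localexponent}, fix $\tau$ as in
Lemma~\ref{lem:radialnondegeneracy} with $U_\tau(0)<2$ and
$|\beta_\tau-p_S|+|\beta_\tau'|\le\varepsilon/2$.

\smallskip\noindent\emph{The nonlinearity.}
For large $S$, choose a smooth periodic function $\beta$ with mean value $p$
such that
\[
\beta=\beta_\tau\ \hbox{ on }[-S,1],\qquad
p_0\le\beta\le p+\varepsilon,\qquad |\beta'|\le\varepsilon.
\]
To do so, continue $\beta_\tau$ to the right of $1$ by rising slowly to
$p+\varepsilon$, staying at this level, and descending slowly to $p_S$. The
length of the constant part is adjusted to give the mean value $p$.

Define $f$ by $tf'(t)/f(t)=\beta(\log t)$ and $f(1)=f_\tau(1)$. If
$\log\omega$ is the period of $\beta$, then $f(\omega t)=\omega^pf(t)$.
Also $t^2f''/f=\beta'+\beta(\beta-1)>0$. We have $f=f_\tau$ on
$[e^{-S},e]$. On $(0,e^{-S}]$, both functions are at most
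$nNe^{-\varepsilon S}t^{p_0}$. Hence, with $C$ independent of $S$,
\begin{equation}\label{eq:smallchange}
|f-f_\tau|+t|f'-f_\tau'|\le Ce^{-\varepsilon S}t^{p_0}\qquad(0<t\le e).
\end{equation}

\smallskip\noindent\emph{The ground state.}
Let $\mathcal E$ be the space of continuous radial functions with norm
$\sup\jy^N|v|$. On a small ball about $U_\tau$ in $\mathcal E$, one has
$v\asymp\jy^{-N}$ and $v<e$. There the map $v\mapsto v-\Phi*f_\tau(v)$ is
$C^1$, and it vanishes at $U_\tau$. The operator
$\phi\mapsto\Phi*(q_\tau\phi)$ is compact on $\mathcal E$. Indeed, it is a
norm limit of such operators with compactly supported potentials, whose
values are multiples of $|y|^{-N}$ outside a fixed ball. By
Lemma~\ref{lem:radialnondegeneracy}, the derivative of the map at $U_\tau$
is invertible.

By \eqref{eq:newton} and \eqref{eq:smallchange}, replacing $f_\tau$ by $f$
changes the map by $O(e^{-\varepsilon S})$ in $C^1$. Fix $S$ so large that
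the new map has a zero $U$ in the ball, with invertible derivative.
Periodicity gives $f(t)\le Ct^p$, and $Np>n+2$. The formula
$-r^{n-1}U'=\int_0^rs^{n-1}f(U)\,ds$ now gives $U'<0$ and \eqref{eq:tail}.

\smallskip\noindent\emph{Nondegeneracy.}
Let $\phi$ be a decaying solution of the linearized equation. Since
$f'(U)\le C\jy^{-4}$, we have $\phi=\Phi*(f'(U)\phi)$. Iteration of
\eqref{eq:newton} gives $\phi=O(\jy^{-N})$. The radial part of $\phi$ thus
belongs to $\mathcal E$, and it vanishes by invertibility.

Consider the coefficient $\phi_l(r)$ of a spherical harmonic of degree
$l\ge1$, and put $w=-U'$. Regularity at zero determines $\phi_l$ up to a
factor. Thus $\phi_1$ is a multiple of $w$. If $l\ge2$ and $\phi_l\ne0$,
normalize $\phi_l\sim r^l$ at zero. The quotient $g=\phi_l/w$ satisfies
\[
(r^{n-1}w^2g')'=\bigl(l(l+N)-(n-1)\bigr)r^{n-3}w^2g.
\]
Hence $g$ and $r^{n-1}w^2g'$ are positive and increasing. By
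\eqref{eq:tail}, $g\ge cr^n$ and $\phi_l\ge cr$ for large $r$. This
contradicts the decay of $\phi$.
\end{proof}

\section{Balanced configurations of point masses}\label{sec:masses}

Fix $f,U,\omega$ from Proposition~\ref{prop:profile}, and set
\[
\mu=\frac2{p-1},\qquad \theta=\omega^{1/\mu},\qquad
Q=\theta^{N-\mu},\qquad \Lambda_*=Q^{2/(n-1)}.
\]
For every $\ell\in\theta^{\mathbb Z}$, the function $\ell^{-\mu}U(x/\ell)$
solves \eqref{eq:main}, and it is asymptotic to $M\ell^{N-\mu}|x|^{-N}$.
The assumptions $n\ge4$ and $0<\mu<\alpha_*$ give
\begin{equation}\label{eq:ratios}
\theta<\Lambda_*<Q<\theta^N.
\end{equation}
We use $k$ profiles of each size, with scales and masses
\[
\ell_j=\theta^{\lfloor j/k\rfloor},\qquad m_j=\ell_j^{N-\mu}=Q^{\lfloor j/k\rfloor}.
\]
If the mass $m_j$ is placed at both points $\pm z_j$ of a line, for
$j\ge1$, then the outward Newtonian field at $z_j$ is
\begin{equation}\label{eq:field}
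G_j(z)=\sum_{i\ge1,\ i\ne j}m_i\frac{\sgn(z_i-z_j)}{|z_i-z_j|^{n-1}}
-\sum_{i\ge1}\frac{m_i}{(z_i+z_j)^{n-1}}.
\end{equation}
For $i\ne j$ and $z_i\ge0$,
\begin{equation}\label{eq:comparison}
\frac{\partial G_j}{\partial z_i}
=-(n-1)m_i\bigl(|z_i-z_j|^{-n}-(z_i+z_j)^{-n}\bigr)\le0.
\end{equation}
We need an equilibrium whose distances grow faster than the scales $\ell_j$,
together with barriers around it.

\begin{proposition}\label{prop:masses}
There are $k\ge2$, $\Lambda\in(\theta,\Lambda_*)$ and
$0<z_1<z_2<\cdots$ such that
\begin{equation}\label{eq:equilibrium}
G_j(z)=0,\qquad z_j\asymp z_{j+1}-z_j\asymp\Lambda^{j/k}\qquad(j\ge1).
\end{equation}
Put $\kappa=1-\log\theta/\log\Lambda\in(0,1)$ and
$z_j^\pm=z_j\pm\eta z_j^{1-\kappa}$. There is $c>0$ such that, for all
sufficiently small $\eta>0$, every sequence $\xi$ with
$z^-\le\xi\le z^+$ satisfies
\begin{equation}\label{eq:barrier}
\pm G_j(\xi)\ge c\eta\,m_jz_j^{1-n-\kappa}\qquad
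\hbox{whenever }\xi_j=z_j^\pm.
\end{equation}
\end{proposition}

\subsection{Self-similar equilibria}

For sequences indexed by $\mathbb Z$, let $\widehat G_j$ be defined by
\eqref{eq:field} with both sums taken over $i\in\mathbb Z$.

\begin{lemma}\label{lem:selfsimilar}
For every sufficiently large $k$ there are $\Lambda\in(\theta,\Lambda_*)$
and a positive increasing sequence $(\zeta_j)_{j\in\mathbb Z}$ with
$\zeta_{j+k}=\Lambda\zeta_j$ and $\widehat G_j(\zeta)=0$ for all $j$.
\end{lemma}
\begin{proof}
Let $\Lambda\in[\theta,\Lambda_*]$, and let $t$ range over the compact
convex set
\[
\mathcal T=\{(t_1,\ldots,t_{k-1}):\ t_{j+1}-t_j\ge\epsilon\ \hbox{ for }0\le j<k\},
\]
where $t_0=0$, $t_k=1$ and $0<\epsilon<1/k$. Put
$\zeta_j=1+(\Lambda-1)t_j$ for $0\le j\le k$, and extend by
$\zeta_{j+k}=\Lambda\zeta_j$. Define
\[
T_j=\sum_{i\le j<l}\frac{m_im_l}{(\zeta_l-\zeta_i)^{n-1}},\qquad
A_j=\sum_{i\in\mathbb Z}\frac{m_im_j}{(\zeta_i+\zeta_j)^{n-1}}.
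\]
These sums converge by \eqref{eq:ratios}. Direct computation gives
\begin{equation}\label{eq:tension}
\begin{gathered}
m_j\widehat G_j=T_j-T_{j-1}-A_j,\\
T_{j+k}=Q^2\Lambda^{1-n}T_j,\qquad
\widehat G_{j+k}=Q\Lambda^{1-n}\widehat G_j.
\end{gathered}
\end{equation}
Moreover, $0<A_j\le Ck$ for $0\le j<2k$, with $C$ independent of
$k,t,\Lambda$.

Map $(t,\Lambda)$ to the point of $\mathcal T\times[\theta,\Lambda_*]$
nearest to $\bigl((t_j-m_j\widehat G_j)_{0<j<k},\,\Lambda+\widehat G_k\bigr)$.
Brouwer's theorem gives a fixed point. At this point,
\begin{equation}\label{eq:variational}
\sum_{j=1}^{k-1}m_j\widehat G_j\,(t_j'-t_j)\ge0,\qquad
\widehat G_k\,(\Lambda'-\Lambda)\le0
\end{equation}
for all $t'\in\mathcal T$ and $\Lambda'\in[\theta,\Lambda_*]$.

Suppose that $t_{a+1}-t_a=\epsilon$ for some $a$. Choose $b$ with
$t_{b+1}-t_b\ge1/k$. Then $T_a\ge c\epsilon^{1-n}$ and $T_b\le C(k)$. If
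$a<b$, move $t_{a+1},\ldots,t_b$ slightly to the right. If $b<a$, move
$t_{b+1},\ldots,t_a$ slightly to the left. In both cases \eqref{eq:tension}
and \eqref{eq:variational} give $T_a\le T_b+Ck^2$. This is impossible when
$\epsilon$ is small in terms of $k$. Hence $t$ is an interior point of
$\mathcal T$, and $\widehat G_j=0$ whenever $k$ does not divide $j$.

For any $0\le a<k$, summation of \eqref{eq:tension} over $a<j\le a+k$ now
yields
\[
m_k\widehat G_k=(Q^2\Lambda^{1-n}-1)T_a-\sum_{j=a+1}^{a+k}A_j.
\]
If $\Lambda=\Lambda_*$, the right side is negative. If $\Lambda=\theta$,
choose $a$ with $t_{a+1}-t_a\le1/k$. The right side is then at least
$ck^{n-1}-Ck^2$, which is positive for large $k$ because $n\ge4$. Both cases
contradict \eqref{eq:variational}. Thus $\theta<\Lambda<\Lambda_*$ and
$\widehat G_k=0$.
\end{proof}

\subsection{Truncation and barriers}

The self-similar configuration accumulates at the origin. We remove its
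inner masses and restore equilibrium by comparison. From now on $k$ and
$\zeta$ are fixed, and constants may depend on them.

\begin{proof}[Proof of Proposition~\ref{prop:masses}]
\emph{Ordered bounds.}
The masses with $i\le0$ have finite sum and pull inward. Therefore
\[
0<G_j(\zeta)\le C\zeta_j^{1-n}\qquad(j\ge1).
\]
For a large integer $j_0$, put $\underline z_j=(\zeta_j-\zeta_{j_0})_+$, and
let $j>j_0$. In passing from $\zeta$ to $\underline z$, the distances from
the $j$th mass to the masses on its right are unchanged. The distances to
all other masses do not increase. Keeping only the change due to its mirror
image, we obtain
\[
\begin{aligned}
G_j(\underline z)&\le G_j(\zeta)
-m_j\bigl[(2\zeta_j-2\zeta_{j_0})^{1-n}-(2\zeta_j)^{1-n}\bigr]\\
&\le\zeta_j^{1-n}\bigl(C-cm_j\zeta_{j_0}/\zeta_j\bigr).
\end{aligned}
\]
Since $Q>\Lambda$, we have $m_j\zeta_{j_0}/\zeta_j\ge cm_{j_0}$. Fix $j_0$
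so large that $G_j(\underline z)<0$ for all $j>j_0$.

\smallskip\noindent\emph{The equilibrium.}
For an integer $I$, set $z_j=\zeta_j$ when $j>I$, and minimize
\[
E=\sum_{i=1}^I\sum_{j>i}m_im_j\bigl[(z_j-z_i)^{-N}+(z_j+z_i)^{-N}\bigr]
+\frac12\sum_{j=1}^Im_j^2(2z_j)^{-N}
\]
over $0<z_1<\cdots<z_I$ with $\underline z_j\le z_j\le\zeta_j$. The minimum
is attained, since $E\to\infty$ at a collision. For $j\le I$ one has
$\partial E/\partial z_j=Nm_jG_j$. If $z_j=\zeta_j$ at the minimizer, then
\eqref{eq:comparison} gives $G_j(z)\ge G_j(\zeta)>0$, and decreasing $z_j$
lowers $E$. If $z_j=\underline z_j$, then $j>j_0$ and
$G_j(z)\le G_j(\underline z)<0$, and increasing $z_j$ lowers $E$. Hence
$G_j(z)=0$ for $j\le I$.

For all $j$ beyond a fixed index,
\[
z_{j+1}-z_j\ge\zeta_{j+1}-\zeta_j-\zeta_{j_0}\ge c\zeta_j.
\]
A lower bound for $z_{j+1}-z_j$ bounds the outward terms in $G_j$. The
equation $G_j=0$ then gives a lower bound for $z_j-z_{j-1}$, or for $z_1$ if
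$j=1$. Downward induction therefore bounds the remaining gaps from below,
uniformly for large $I$. A diagonal limit as $I\to\infty$ satisfies
\eqref{eq:equilibrium}.

\smallskip\noindent\emph{The barriers.}
The linearization of $G/(n-1)$ at $z$ is
\[
(\mathcal As)_j=\sum_{i\ne j}m_i\frac{s_j-s_i}{|z_i-z_j|^n}
+\sum_im_i\frac{s_j+s_i}{(z_i+z_j)^n}.
\]
Its off-diagonal entries are negative. Homogeneity gives $\mathcal Az=0$,
and the constant sequence satisfies
$(\mathcal A\mathbf 1)_j\ge2m_j(2z_j)^{-n}$. For $t>0$, put
$s_i=\min\{z_i,t\}$. Then $(\mathcal As)_j\ge(\mathcal Az)_j=0$ if
$z_j\le t$, and $(\mathcal As)_j\ge t(\mathcal A\mathbf1)_j$ if $z_j>t$.
Since
\[
z_i^{1-\kappa}=\kappa(1-\kappa)\int_0^\infty\min\{z_i,t\}\,t^{-1-\kappa}\,dt,
\]
it follows that $(\mathcal Az^{1-\kappa})_j\ge cm_jz_j^{1-n-\kappa}$.

Each distance in \eqref{eq:field} is comparable to $\max\{z_i,z_j\}$. Its
relative change in passing from $z$ to $z^\pm$ is $O(\eta z_j^{-\kappa})$.
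Also $\sum_im_i\max\{z_i,z_j\}^{1-n}\le Cm_jz_j^{1-n}$. Taylor's formula
gives
\[
\pm G_j(z^\pm)\ge m_jz_j^{1-n}\bigl(c\eta z_j^{-\kappa}-C\eta^2z_j^{-2\kappa}\bigr).
\]
For small $\eta$ the intervals $[z_j^-,z_j^+]$ are disjoint, and
\eqref{eq:comparison} yields \eqref{eq:barrier}.
\end{proof}

\section{Nonradial ground states}\label{sec:gluing}

We now replace each point mass by a rescaled copy of $U$. The equation is
first treated up to one multiplier at each peak. This multiplier is
proportional to $G_j$ to leading order, so the barriers force it to vanish.
We use throughout that $f(t)\le Ct^p$, $f'(t)\le Ct^{p-1}$,
$|f''(t)|\le Ct^{p-2}$ and $N(p-1)>4$.

\subsection{The linear problem}

Let $X$ be the space of measurable functions on $\R^n$ that are invariant
under rotations about the $y_n$ axis and have finite norm
$\|g\|=\|\jy^3g\|_\infty$. Put $Z=\partial_nU$ and $Y=\chi_0Z$, where
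$\chi_0\in C_c^\infty(B_1)$ is radial, nonnegative and nonzero.

\begin{lemma}\label{lem:linear}
For every $h\in X$ there is a unique pair
$(g,\lambda)=(\mathcal Sh,\lambda(h))$ in $X\times\R$ with
\[
g-f'(U)\,\Phi*g=h+\lambda Y,\qquad \int gY\,dy=0.
\]
The linear maps $\mathcal S$ and $\lambda$ are bounded and sequentially
weak-$*$ continuous.
\end{lemma}
\begin{proof}
By \eqref{eq:newton}, $|\Phi*g|\le C\|g\|\jy^{-1}$, and these potentials are
locally equicontinuous for bounded $\|g\|$. Thus $g\mapsto f'(U)\Phi*g$ is
compact on $X$. By the Fredholm alternative, it suffices to prove uniqueness
for $h=0$.

Multiply the equation by $Z=\Phi*(f'(U)Z)$ and integrate. The left side
vanishes, and $\int YZ>0$, so $\lambda=0$. Proposition~\ref{prop:profile}
and axial symmetry show that $\Phi*g$ is a multiple of $Z$. Hence $g$ is a
multiple of $f'(U)Z$. Since $f'>0$, the side condition gives $g=0$.
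Finally, both equations pass to weak-$*$ limits of bounded sequences, so
uniqueness gives the continuity assertion.
\end{proof}

\subsection{Superposition of profiles}

For a large parameter $L$ and a sequence $\xi$ with $z^-\le\xi\le z^+$, set
\[
R_j=Lz_j,\qquad x_j=L\xi_je_n,\qquad
\delta_j=\frac{\ell_j}{R_j}\asymp L^{-1}z_j^{-\kappa}.
\]
In this section $x_j$ denotes a center, rather than a coordinate. Divide the
upper half-space into the cells
\[
\Omega_j=\{x:\ x\cdot e_n>0,\ \rho_{j-1}\le|x|<\rho_j\},\qquad
\rho_0=0,\quad\rho_j=\frac{R_j+R_{j+1}}2.
\]
By \eqref{eq:equilibrium}, we can fix $\eta$ so small that
\eqref{eq:barrier} holds and
\[
B_{cR_j}(x_j)\subset\Omega_j\subset B_{CR_j}(x_j).
\]
Every center $\pm x_i$ other than $x_j$ then has distance at least
$c\max\{R_i,R_j\}$ from $\Omega_j$. Here and below, constants are
independent of $L$, $j$ and $\xi$.

By \eqref{eq:ratios}, the sequences $m_j$ and $m_j\delta_j$ grow
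geometrically, whereas $m_jR_j^{-N}$ and $\delta_j$ decay geometrically.
Therefore
\begin{equation}\label{eq:sums}
\sum_{i\ge1}\frac{m_i\delta_i^a}{\max\{R_i,R_j\}^N}
\le C\frac{m_j\delta_j^a}{R_j^N}=C\ell_j^{-\mu}\delta_j^{N+a}\qquad(a=0,1).
\end{equation}

Given $g_j\in X$ with $\|g_j\|\le K$, define
\[
U_j(x)=\ell_j^{-\mu}U\Bigl(\frac{x-x_j}{\ell_j}\Bigr),\qquad
\gamma_j(x)=\mathbf 1_{\Omega_j}(x)\,\ell_j^{-\mu-2}\delta_j^N
g_j\Bigl(\frac{x-x_j}{\ell_j}\Bigr).
\]
With a bar denoting reflection in $\{x\cdot e_n=0\}$, put
\begin{equation}\label{eq:ansatz}
u=\sum_{j\ge1}\bigl(U_j+\overline U_j\bigr)
+\sum_{j\ge1}\Phi*\bigl(\gamma_j+\overline\gamma_j\bigr).
\end{equation}

We describe $u$ on one cell. Write $\delta=\delta_j$, $x=x_j+\ell_jy$ and
$D_j=(\Omega_j-x_j)/\ell_j$. Then $\delta\jy\le C$ on $D_j$. In the variable
$y$, set
\[
\begin{gathered}
\widetilde u=\ell_j^\mu u,\qquad
V=\ell_j^\mu\Bigl(\sum_{i\ne j}U_i+\sum_i\overline U_i\Bigr),\qquad
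P=-\Delta_yV,\\
H=M\ell_j^\mu\Bigl(\sum_{i\ne j}\frac{m_i}{|x-x_i|^N}
+\sum_i\frac{m_i}{|x+x_i|^N}\Bigr),\\
\mathcal N=f(\widetilde u)-f(U)-f'(U)(\widetilde u-U),\\
h_j=\mathbf1_{D_j}\Bigl\{\delta^{-N}\bigl[f(\widetilde u)-f(U)-P\bigr]
-f'(U)\,\Phi*g_j\Bigr\}.
\end{gathered}
\]
Constants marked with $K$ may also depend on $K$.

\begin{lemma}\label{lem:cell}
The series \eqref{eq:ansatz} converge locally uniformly. If $L\ge L_0(K)$,
then on $D_j$,
\begin{gather}
0\le V,H\le C\delta^N,\qquad
|V-H|+|\widetilde u-U-V-\delta^N\Phi*g_j|\le C_K\delta^{N+1},\label{eq:cellexpansion}\\
\tfrac12U\le\widetilde u\le CU,\qquad
|\mathcal N|+|P|\le C_K\delta^{N+2}\jy^{-2}.\label{eq:cellremainder}
\end{gather}
Moreover, $\|h_j\|\le C_0+C_K\delta_j$, where $C_0$ is independent of $K$.
\end{lemma}
\begin{proof}
The estimates for $V$, $H$ and $V-H$ follow from \eqref{eq:tail} and
\eqref{eq:sums}. Next,
\[
|\gamma_i|\le Km_i\delta_iR_i^{1-N}|x-x_i|^{-3},\qquad
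\int|\gamma_i|\,dx\le CKm_i\delta_i.
\]
Use the first bound and $\Phi*|\cdot|^{-3}=c|\cdot|^{-1}$ when
$|x-x_i|\le CR_i$, and use the second bound otherwise. For $x\in\Omega_j$
and $i\ne j$, this gives
\[
|\Phi*\gamma_i(x)|\le CKm_i\delta_i\max\{R_i,R_j\}^{-N}.
\]
The same estimate holds for every $\overline\gamma_i$. By \eqref{eq:sums},
these terms contribute at most $CK\delta^{N+1}$ to $\widetilde u$. The
remaining term contributes $\delta^N\Phi*(\mathbf1_{D_j}g_j)$. Since
$D_j\supset B_{c/\delta}$, we have
$|\Phi*(\mathbf1_{\R^n\setminus D_j}g_j)|\le CK\delta$. This proves the
convergence assertion and \eqref{eq:cellexpansion}.

On $D_j$, we have $V\le CU$ and
$|\widetilde u-U-V|\le C_K\delta^N\jy^{-1}\le C_K\delta U$. These give the
bounds for $\widetilde u$ when $L$ is large. Consequently,
\[
|\mathcal N|\le CU^{p-2}|\widetilde u-U|^2\le C_K\delta^{2N}\jy^{N-4},\qquad
0\le P\le CV^p\le C\delta^{N+4}.
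\]
Since $N\ge2$ and $\delta\jy\le C$, we obtain \eqref{eq:cellremainder}.
Finally, on $D_j$,
\[
h_j=\delta^{-N}\bigl[f'(U)(\widetilde u-U-\delta^N\Phi*g_j)+\mathcal N-P\bigr].
\]
Its absolute value is at most $(C+C_K\delta)\jy^{-4}+C_K\delta^2\jy^{-2}$,
which proves the last assertion.
\end{proof}

Fix $K=\|\mathcal S\|(C_0+1)$. If $g_j=\mathcal Sh_j$, then the definition
of $h_j$ gives
\begin{equation}\label{eq:projected}
-\Delta\widetilde u=f(U)+P+\delta^Ng_j
=f(\widetilde u)+\delta^N\lambda(h_j)Y\qquad\hbox{in }D_j.
\end{equation}

\subsection{The force balance}

\begin{lemma}\label{lem:force}
There is a constant $c_*>0$ such that, if $L$ is large and
$g_j=\mathcal Sh_j$, then
\[
\frac{\lambda(h_j)}{\delta_j}=c_*\frac{z_j^{n-1}}{m_j}G_j(\xi)+O(\delta_j).
\]
\end{lemma}
\begin{proof}
Choose a radial cutoff $\chi$ supported in $B_{c/\delta}\subset D_j$ and
equal to one on $B_{c/(2\delta)}$, with $|\nabla\chi|\le C\delta$ and
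$|D^2\chi|\le C\delta^2$. Put $\mathcal L=-\Delta-f'(U)$. By
\eqref{eq:projected},
\[
\int(\widetilde u-U)\,\mathcal L(\chi Z)
=\int\mathcal N\chi Z+\delta^N\lambda(h_j)\int YZ.
\]
The first integral on the right is $O(\delta^{N+2})$, by
\eqref{eq:cellremainder} and $Z=O(\jy^{1-n})$.

Since $\mathcal LZ=0$, the function $\mathcal L(\chi Z)$ is supported where
$|y|\asymp\delta^{-1}$. Its $L^1$ norm is $O(\delta)$ by \eqref{eq:tail}.
On this annulus, \eqref{eq:cellexpansion} gives
$\widetilde u-U=H+O(\delta^{N+1})$. The function $H$ is harmonic in
$B_{c/\delta}$. Up to $O(\delta^{N+2})$, the left side therefore equals
\[
\begin{aligned}
\int H\,\mathcal L(\chi Z)&=-\int\chi H\,\partial_n[f(U)]
=\int f(U)\,\partial_n(\chi H)\\
&=\partial_nH(0)\int_{\R^n}f(U)+O(\delta^{N+3}).
\end{aligned}
\]
In the last step we used the mean value property of $\partial_nH$, together
with $f(U)\le C\jy^{-n-2}$ and $H\le C\delta^N$. Direct differentiation
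gives
\[
\partial_nH(0)=MN\ell_j^{\mu+1}L^{1-n}G_j(\xi)
=MN\delta^{N+1}\frac{z_j^{n-1}}{m_j}G_j(\xi).
\]
The assertion follows with $c_*=MN\int f(U)\big/\int YZ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonradial}]
The function $f$ of Proposition~\ref{prop:profile} extends to a $C^1$
function on $[0,\infty)$ with $f(0)=f'(0)=0$, and it has all the stated
properties. It remains to construct $u$.

\smallskip\noindent\emph{The fixed point.}
Consider
\[
\mathcal K=\prod_{j\ge1}\Bigl([z_j^-,z_j^+]\times\{g\in X:\|g\|\le K\}\Bigr),
\]
with the weak-$*$ topology on each ball and the product topology on
$\mathcal K$. This set is convex, compact and metrizable. Let $\Pi_j$ be the
nearest-point projection of $\R$ onto $[z_j^-,z_j^+]$. For large $L$,
Lemma~\ref{lem:cell} shows that
\[
(\xi_j,g_j)_{j\ge1}\longmapsto
\bigl(\Pi_j(\xi_j-\lambda(h_j)),\ \mathcal Sh_j\bigr)_{j\ge1}
\]
maps $\mathcal K$ into itself.

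This map is continuous. Indeed, along a convergent sequence in $\mathcal K$,
each term of \eqref{eq:ansatz} and each $\Phi*g_j$ converge locally
uniformly. The tails of the series are uniformly small on compact sets, by
the estimates in Lemma~\ref{lem:cell}. Thus each $h_j$ converges almost
everywhere and stays bounded in $X$. It converges weak-$*$, and
Lemma~\ref{lem:linear} applies. The Schauder--Tychonoff theorem gives a
fixed point.

\smallskip\noindent\emph{Vanishing of the multipliers.}
Recall that $\delta_j\le CL^{-1}z_j^{-\kappa}$ and that $\eta$ is fixed. If
$L$ is large, Lemma~\ref{lem:force} and \eqref{eq:barrier} give, for all
$j$ at the fixed point,
\[
\pm\lambda(h_j)>0\qquad\hbox{whenever }\xi_j=z_j^\pm.
\]
On the other hand, $\xi_j=\Pi_j(\xi_j-\lambda(h_j))$ forces $\xi_j=z_j^-$
if $\lambda(h_j)>0$, and $\xi_j=z_j^+$ if $\lambda(h_j)<0$. Hence
$\lambda(h_j)=0$ for every $j$.

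The function $u$ is positive by \eqref{eq:cellremainder}. By
\eqref{eq:ansatz}, its distributional Laplacian is locally bounded in
$\R^n$. Equation \eqref{eq:projected}, the identity
$f(\ell_j^{-\mu}t)=\ell_j^{-\mu-2}f(t)$ and the reflection symmetry show
that $-\Delta u=f(u)$ almost everywhere. Elliptic regularity makes $u$ a
smooth solution of \eqref{eq:main}.

\smallskip\noindent\emph{Decay and shape.}
On $\Omega_j$ we have
\[
u\le C\ell_j^{-\mu}\asymp z_j^{-\mu\log\theta/\log\Lambda}.
\]
Since $\Lambda<\Lambda_*$,
\[
\frac{\mu\log\theta}{\log\Lambda}>\frac{(n-1)\mu}{2(N-\mu)}=\alpha_p.
\]
Thus $u$ is a ground state and $u=O(|x|^{-\alpha_p})$. As $j\to\infty$,
\eqref{eq:cellexpansion} gives $\widetilde u\to U$ uniformly on
$\overline{B_1}$. Hence $u$ has a local maximum in $B_{\ell_j}(x_j)$ for
every large $j$.

A positive function that vanishes at infinity has at most one center of
radial symmetry. Since $u(-x)=u(x)$, this center could only be the origin.
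However, the point $|x_j|e_1$ lies in $\overline{\Omega_j}$ at distance
comparable to $R_j$ from $x_j$. By \eqref{eq:cellremainder},
\[
\frac{u(|x_j|e_1)}{u(x_j)}\le C\delta_j^N\longrightarrow0.
\]
Therefore $u$ is not radial about any point.
\end{proof}

\end{document}
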